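\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\bb}{\mathfrak b}
\newcommand{\vv}{\mathsf v}
\newcommand{\V}{\mathrm V}
\newcommand{\hV}{\widehat{\mathrm V}}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tK}{\widetilde K}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sI}{\mathsf I}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sM}{\mathsf M}
\newcommand{\sS}{\mathsf S}
\newcommand{\cW}{\mathcal W}
\newcommand{\Win}{\mathsf{Win}}
\newcommand{\pr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Rep}{Rep}
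\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hilb}{Hilb}

\title{Frobenius Intertwiners for Nakajima Quiver Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the quantum difference and quantum differential equations of every Nakajima quiver variety have an overconvergent $p$-adic Frobenius intertwiner whose constant term is the $p$-adic Gamma class. The intertwiner is a capped vertex function with a $p$-adic analytic descendent. To control it we give a finite procedure that computes the capped vertex for any quiver, stability condition and descendent. This procedure locates the poles of the capped vertex and proves its invariance under flops. Our method also proves the conjecture of Bai, Pomerleano and Seidel for anticanonical Fano quotients of a vector space by a reductive group.
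\end{abstract}

\section{Introduction}

The capping operator $\Psi(z)$ of a Nakajima variety $X$ was introduced in \cite{Ok17}. It converts bare vertex functions into capped ones, and it is the fundamental solution of the quantum difference equation of $X$ \cite{OS}. Ayers and Smirnov \cite{AS} used the structure of $\Psi(z)$ to compute one family of capped descendent vertex functions of $\Hilb^n(\C^2)$, and found rational functions of $z$. In this paper we argue in the opposite direction. We obtain uniform control of the capped vertex for every quiver and every descendent, and deduce from it an arithmetic property of $\Psi(z)$.

Over the $p$-adic numbers, a Gauss--Manin connection is related to its pullback under $z\mapsto z^p$ by a gauge transformation that continues analytically beyond the unit disk. Mirror symmetry suggests that quantum differential and difference equations behave in the same way. Smirnov \cite{Sm24} confirmed this for $T^*\mathbb P^n$, where the equation is $q$-hypergeometric, and expressed the constant term of the gauge transformation through a $p$-adic gamma function. We prove it for all Nakajima varieties.

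\subsection{Content of the Paper}

Let $X$ be a Nakajima variety with dimension vector $\vv$, stability condition $\theta$ and torus $T$. We write $TX=T^{1/2}+\hbar^{-1}(T^{1/2})^*$. For each tautological line bundle $L_\chi$ the capping operator satisfies the quantum difference equation
\begin{equation}\label{qde}
\Psi(z;q)\,L_\chi=\sM_\chi(z;q)\,\Psi(zq^\chi;q).
\end{equation}
Our normalizations are fixed in Section \ref{background}.

Let $p$ be an odd prime and let $q\in 1+p\Z_p$, $q\ne1$. We specialize the equivariant parameters to
\[
a=q^s,\qquad s\in p\cdot\mathrm{cochar}(T)\otimes\Z_p .
\]
We call $s$ \emph{non-resonant} if $\pr{\chi,s}\notin\Z$ for all $\chi$ in a finite set of nontrivial characters of $T$, listed in Section \ref{frobsec}. This ensures that $\Psi$ is defined at $a$. The Gamma class of $X$ is
\begin{equation}\label{gamma}
\Gamma_X=\prod_{w\in T^{1/2}}\frac{\Gamma_{p,q}(\log_q w)}{\Gamma_{p,q}(\log_q \hbar w)},
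\end{equation}
where $w$ runs over the $K$-theoretic Chern roots and $\Gamma_{p,q}$ is Koblitz's $p$-adic $q$-gamma function.

\begin{defn}\label{overdef}
A series in the K\"ahler parameters $z$ is overconvergent if, for some $\eta<1$, it is the expansion of a $p$-adic analytic function on
\[
\mathcal D_\eta=\{\,\eta\le|z_i|\le\eta^{-1},\quad |1-z^\beta|\ge\eta\ \text{ for all } 0<\beta\le\vv\,\}.
\]
\end{defn}

The expansion is taken in the part of $\mathcal D_\eta$ where $\log|z^\beta|$ and $\theta\cdot\beta$ have opposite signs. Our main result is the following.

\begin{thm}[Theorem \ref{main}]\label{mainintro}
For every Nakajima variety $X$ and every non-resonant $s$, the operator
\[
U(z)=\Psi(z;q)\;\Gamma_X\;\Psi(z^p;q^p)^{-1}
\]
is overconvergent. It satisfies $\sM_\chi(z;q)\,U(zq^\chi)=U(z)\,\sM_\chi(z^p;q^p)$.
\end{thm}

The last identity holds formally with any class in place of $\Gamma_X$. The point of the theorem is that the Gamma class gives a solution which continues analytically. In particular $U(z)$ is a rational function modulo every power of $p$ (Corollary \ref{congr}). As in \cite{Sm24}, the two equations have exponents $s$ and $s/p$ with respect to their steps $q$ and $q^p$. We do not discuss integer shifts of the exponents.

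There is a parallel statement for the quantum differential equation. Let $\Psi(z;\kappa)$ be the cohomological capping operator, where $\kappa$ is the weight of the rotation of $\mathbb P^1$. Let $\Gamma_p(TX)$ be the multiplicative class of Morita's gamma function.

\begin{thm}[Theorem \ref{cohmain}]
For every Nakajima variety $X$ and every non-resonant value $s$ of the equivariant parameters, $\Psi(z;1)\,\Gamma_p(TX)\,\Psi(z^p;p)^{-1}$ is overconvergent.
\end{thm}

Both theorems rest on a description of all capped vertex functions $\hV^{\tau}(z)$.

\begin{thm}[Theorem \ref{capped}]\label{cappedintro}
For any Nakajima variety and any descendent $\tau$, the capped vertex $\hV^\tau(z)$ is obtained from $\tau$ by a finite, explicit reduction of Laurent polynomials. It is a rational function whose denominator is a product of factors
\[
1-q^{j}\hbar^{e(\beta)}z^{\beta},\qquad j\ge0,\quad 0<\pm\beta\le\vv,
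\]
with $e(\beta)$ given by \eqref{ebeta}. Its numerator and denominator have degree at most linear in the degree of $\tau$. For two stability conditions there is an invertible rational matrix $\mathsf C(z)$, independent of $\tau$ and $q$, such that $\hV^\tau_{\theta'}=\mathsf C(z)\hV^\tau_\theta$.
\end{thm}

Rationality was proved for instanton moduli spaces in \cite{Sm16} and for general quivers by Zhu \cite{Zhu}, using quantum groups. Zhu also expresses the change of stability through fusion operators. Explicit formulas for particular descendents appear in \cite{DS,AS,AD}. Our proof is independent of these works. The location of the poles and the linear bound are what the $p$-adic argument needs.

Bai, Pomerleano and Seidel \cite{BPS} conjectured that the quantum connection of a Fano manifold has an overconvergent Frobenius structure with constant term given by $\Gamma_p(TX)$. They proved this for toric Fano manifolds and Grassmannians. Our argument gives the following.

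\begin{thm}[Theorem \ref{fano}]
The conjecture holds for every projective quotient $V/\!\!/_{\det V}G$ of a vector space by a connected reductive group that acts freely on the semistable locus.
\end{thm}

This includes all partial flag varieties of type $A$, and the moduli spaces of representations of acyclic quivers for which the canonical stability has no strictly semistable points.

For an abelian gauge group our equations are hypergeometric, and Frobenius structures on hypergeometric differential equations go back to Dwork \cite{Dw}; see also \cite{Ke}. A different Frobenius operator for Nakajima varieties, defined at roots of unity $q$, is studied in \cite{KS}.

\subsection{Idea of the proof}

The bare vertex function has the shape
\[
\V^\tau(z;q)=\sum_d z^{d}\,\tau(xq^d)\cdot(\text{ratio of $q$-Pochhammer symbols}),
\]
where $x$ denotes the Chern roots of the tautological bundles. Passing from $(z,q)$ to $(z^p,q^p)$ keeps the degrees divisible by $p$ and deletes the Pochhammer factors whose index is prime to $p$. The deleted factors form a ratio of $p$-adic gamma functions. Hence
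\[
\Gamma_X\,\V^\tau(z^p;q^p)=\V^{\tau\varphi}(z;q),
\]
where $\varphi$ is a locally analytic function of $\log_q x\in\Z_p^r$. Applying $\Psi(z;q)$, we see that $U(z)$ is computed by capped vertices with descendents $\tau\varphi$.

By a theorem of Amice, $\varphi$ is a sum of polynomials $\varphi_n$ of degree $n$ and exponentially small size. So it suffices to bound the capped vertex of a $p$-adically bounded descendent of degree $n$ by a power of $n$. We bound it on a polydisk of radius $1-O(1/n)$ by means of the series. The linear degree bound in Theorem \ref{cappedintro} then carries the estimate to radius one. This step is in the spirit of Dwork and Robba \cite{DR}.

To prove Theorem \ref{cappedintro} we embed $K_T(X)$ in the $K$-theory of the tripled quiver, where the descendents obey simple two-term relations. These relations reduce any descendent to a magic window in the sense of \cite{SV,HS}, and on the window the capped vertex has no quantum corrections. The principle that degree bounds on a descendent force such a vanishing is due to Okounkov \cite{Ok17} and Aganagic--Okounkov \cite{AO}. The tripled quiver is used for related purposes in \cite{HS,Ok20,COZZ}.

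\section{Background}\label{background}

Throughout, $C$ denotes a positive constant that may change from line to line. It may depend on the variety, on $p$ and on $q$, but not on the degree of a descendent or of a quasimap.

\subsection{Quiver Varieties}

Let $\Rep$ be the space of framed representations of a quiver with vertex set $I$ and dimension vector $\vv\ne0$. Loops and multiple edges are allowed. Put $G=\prod_i GL(\vv_i)$ and $\g=\mathrm{Lie}(G)$. Let $T$ be the product of the torus scaling the arrows and the framing coordinates with $\C^\times_\hbar$. Set
\[
N=\Rep\oplus\,\hbar^{-1}\Rep^*,\qquad M=N\oplus\hbar\g,\qquad T^{1/2}=\Rep-\g .
\]
The moment map $\mu:N\to\hbar^{-1}\g^*$ defines the $G\times T$-invariant function
\[
\cW(n,\xi)=\pr{\mu(n),\xi}
\]
on $M$, the representation space of the tripled quiver.

We fix a character $\theta\in\Z^I$ of $G$ with $\theta\cdot\beta\ne0$ for all $0<\beta\le\vv$. Then semistable points of $M$ are stable and have trivial stabilizers. We obtain smooth varieties
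\[
X=\mu^{-1}(0)^s/G\ \overset{i}{\hookrightarrow}\ Y=N^s/G\ \hookrightarrow\ \tY=M^s/G ,
\]
on which $L_\theta$ is ample. We assume that $X$ is nonempty. The loci $X^T$ and $Y^T$ are proper.

The $R(T)$-module $K_T(X)$ is free and generated by tautological classes, and its Euler pairing is nondegenerate \cite{Na,MN}. Since $\chi(Y,i_*\alpha\otimes\tau)=\chi(X,\alpha\otimes\tau)$, the map $i_*$ is injective. Let $\F$ be the fraction field of $R(T)$, and put $K=K_T(X)\otimes\F$ and $\tK=K_T(\tY)\otimes\F$. We write $\eu(E)=\sum_k(-1)^k\Lambda^kE^*$ and
\[
\Delta=\eu(\hbar^{-1}\g^*),\qquad\text{so that}\qquad i_*(\tau|_X)=\tau\Delta|_Y .
\]

Let $H\subset G$ be the diagonal torus, with coordinates $x=(x_1,\dots,x_r)$, cocharacter lattice $\Lambda=\Z^r$ and Weyl group $W$. The image of $d\in\Lambda$ in $\Z^I$ is denoted by $\bar d$. A \emph{cut} is a nonzero $\lambda\in\Lambda$ such that $\lambda$ or $-\lambda$ lies in $\{0,1\}^r$. The nonzero $H$-weights of $M$ have the form $x_i^{\pm1}$ or $x_i/x_j$, and those of $\Rep$ span $\Lambda^*$ because $X\neq\emptyset$. Thus:
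\begin{itemize}
\item a weight pairs with a cut to $0$ or $\pm1$, and $\pr{\theta,\lambda}\neq0$ for every cut;
\item every hyperplane spanned by weights is orthogonal to a cut;
\item every $\Q$-basis consisting of weights is a $\Z$-basis of $\Lambda^*$.
\end{itemize}
For a cut $\lambda$ the number
\begin{equation}\label{ebeta}
e(\bar\lambda)=\#\{\text{weights $w$ of }\Rep:\pr{w,\lambda}=1\}-\#\{\text{roots }\alpha:\pr{\alpha,\lambda}=1\}
\end{equation}
depends only on $\bar\lambda$.

\subsection{Quasimaps and Vertex Functions}

We follow \cite[Section 7]{Ok17}. The torus $\C^\times_q$ acts on $\mathbb P^1$ with tangent weight $q$ at $0$. For $\tau\in R(G\times T)$, the bare vertex $\V^\tau(z)$ and the capped vertex $\hV^\tau(z)$ are the generating series of the push-forwards to $X$, under evaluation at $\infty$, of
\[
\mathsf{ev}_0^*(\tau)\otimes\mathcal O_{vir}\otimes\Big(\mathcal K_{vir}\otimes\frac{\det T^{1/2}_\infty}{\det T^{1/2}_0}\Big)^{1/2}.
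\]
One uses quasimaps nonsingular at $\infty$ for the first and relative to $\infty$ for the second. Here $\mathcal K_{vir}$ is taken relative to the stack of domain curves. We divide by $\mathcal K_X^{1/2}$, so that both series begin with $\tau|_X$. We also absorb the factor $(-\hbar^{1/2})^{-\deg T^{1/2}}$ into $z$.

Let $(y)_m=(y;q)_\infty/(q^my;q)_\infty$ for $m\in\Z$. For $d\in\Lambda$ and $f\in R(G\times T)$ put
\begin{equation}\label{Idef}
\sA_d(x)=\prod_{w\in\Rep}\frac{(\hbar w)_{\pr{w,d}}}{(qw)_{\pr{w,d}}}\prod_{\text{roots }\alpha}\frac{(qx^\alpha)_{\pr{\alpha,d}}}{(q\hbar x^\alpha)_{\pr{\alpha,d}}},
\qquad
\sI^f=\sum_{d\in\Lambda}z^{\bar d}f(xq^d)\,\sA_d(x).
\end{equation}

The series $\sI^f$ has coefficients in $\tK(q)$, in the following sense. Let superscripts $\ge0$, $0$, $<0$ refer to the weights of $d$, and let $P_d\subset G$ be the parabolic subgroup with Lie algebra $\g^{\ge0}$. Then
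\[
\sA_d=u_d\cdot\eu(M^{<0})/\eu(\g^{<0}),
\]
where $u_d$ is a monomial times a product of factors $(1-q^kw)^{\pm1}$ with $k\ne0$. So the terms of \eqref{Idef} in the $W$-orbit of $d$ add up to the push-forward of $f(xq^d)u_d$ along the proper map
\begin{equation}\label{Fd}
F_d(M)=(M^{\ge0}\cap M^s)/P_d\longrightarrow\tY .
\end{equation}
By the Hilbert--Mumford criterion, $F_d(M)$ is empty unless
\begin{equation}\label{cone}
|d|\le C\pr{\theta,d}.
\end{equation}
All series below have finitely many terms $z^\beta$ with $\theta\cdot\beta$ below any given bound. Rational functions are expanded accordingly.

\begin{prop}\label{bare}
We have $i_*\V^\tau=\sI^{\tau\Delta}|_Y$.
\end{prop}

\begin{proof}
This is the usual localization computation. A $\C^\times_q$-fixed quasimap that is nonsingular at $\infty$ has the form $y\mapsto y^d\cdot n$ with $n\in N^{\ge0}$ stable and $\mu(n)=0$. So the fixed locus is the union over $d\in\Lambda/W$ of the zero loci of $\mu$ in $F_d(N)$. Its virtual structure sheaf is the Koszul class of $\mu$, viewed as a section of $(\hbar^{-1}\g^*)^{\ge0}$; see \cite{We}. Push-forward from $F_d(N)$ to $Y$ multiplies by $\eu(N^{<0})/\eu(\g^{<0})$ and symmetrizes. Together with the Koszul class this gives $\Delta\cdot\eu((TX)^{<0})$.

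The moving part of the virtual tangent space is $T_{vir}-TX+(TX)^{<0}$. Hence $d$ contributes $\Delta\,\tau(xq^d)/\eu(T_{vir}-TX)$, times the square root. A pair of weights $w,\hbar^{-1}w^{-1}$ with $\pr{w,d}=m$ adds $\sum_{k=1}^m(q^kw-q^{1-k}\hbar^{-1}w^{-1})$ to $T_{vir}-TX$, with the usual convention for $m<0$. It therefore gives the factor $(-\hbar^{1/2})^{-m}(\hbar w)_m/(qw)_m$. With our normalization of $z$, the product over $w\in T^{1/2}$ is $\sA_d(x)\Delta(xq^d)/\Delta(x)$.
\end{proof}

\subsection{Capping Operators}

\begin{thm}[Sections 7.4 and 8.1 of \cite{Ok17}]\label{okthm}
There is an operator $\Psi=1+O(z)$ such that $\hV^\tau=\Psi\V^\tau$ for all $\tau$. The coefficients of $\hV^\tau$ are Laurent polynomials in $q$. The coefficients of $\Psi-1$ are rational in $q$, regular at $q=0$, and vanish at $q=\infty$.
\end{thm}

The last assertion holds because $q$ enters the coefficients of $\Psi-1$ only through the factor $(1-q\psi)^{-1}$ coming from the node at $\infty$. Here $\psi$ is the cotangent line of the bubble.

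\subsection{Magic Windows}

Let $E$ be the list consisting of the weights $w$ of $\Rep$ that are nontrivial on $H$, and of the positive roots $\alpha$. For $e\in E$ let $\nu_e\in\Lambda^*$ be its restriction to $H$. Define characters $b_e,c_e$ of $T$ by
\begin{equation}\label{bc}
(b_ex^{\nu_e},\,c_ex^{\nu_e})=
\begin{cases}(\hbar w,\ w)& e=w,\\ (\hbar^{-1}x^\alpha,\ \hbar x^\alpha)& e=\alpha.\end{cases}
\end{equation}
The weights of $M$ that are nontrivial on $H$ are $c_ex^{\nu_e}$ and $(b_ex^{\nu_e})^{-1}$. Let $M'\subset M$ be the sum of these weight spaces. Consider the zonotopes
\[
Z_0=\sum_{w\in E}[0,1]\,\nu_w,\qquad Z=Z_0+\sum_{\alpha>0}[0,1]\,\alpha=\sum_{e\in E}[0,1]\,\nu_e .
\]
Their facets lie in hyperplanes $\pr{\,\cdot\,,\lambda}\in\Z$ with $\lambda$ a cut. Fix a sufficiently small $\varepsilon>0$. Let $\Win\subset R(G\times T)$ be the submodule of Laurent polynomials whose exponents in $x$ lie in $Z_0-\varepsilon\theta$. These exponents also lie in $Z_0$.

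\begin{thm}[Halpern-Leistner and Sam \cite{HS}]\label{hls}
Let $\mathcal U$ be the sum of the irreducible $G$-modules with weights in $Z_0-\varepsilon\theta$. The associated bundle $\mathcal T$ is a tilting generator on $\tY$, with endomorphism algebra $\mathcal A=(\mathrm{End}\,\mathcal U\otimes\C[M])^G$. The same holds for the toric variety $M'/\!\!/_\theta H$ and the characters of $H$ in $Z-\varepsilon\theta$.
\end{thm}

This is the main theorem of \cite{HS}, applied to the self-dual representations $M$ and $M'$. The algebra $\mathcal A$ has finite global dimension and is graded by polynomial degree, with semisimple part in degree zero. Consequently restriction is an isomorphism
\begin{equation}\label{winiso}
\Win\xrightarrow{\ \sim\ }K_T(\tY),
\end{equation}
and the graded simple $\mathcal A$-modules give classes dual to the summands of $\mathcal T$. These dual classes are supported over the origin of $\mathrm{Spec}\,\C[M]^G$. The same remarks apply to the toric variety, equivariantly for the torus scaling all coordinates of $M'$.

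\subsection{$p$-adic Gamma Functions}

Let $q\in1+p\Z_p$ and put $[u]=(1-q^u)/(1-q)$ for $|u|\le1$, with $[u]=u$ if $q=1$. The map $u\mapsto[u]$ is an analytic isometry, and it maps $\Z_p$ onto itself. The gamma function of Koblitz \cite{Ko} is the continuous function $\Gamma_{p,q}:\Z_p\to\Z_p^\times$ with $\Gamma_{p,q}(0)=1$ and
\[
\Gamma_{p,q}(u+1)/\Gamma_{p,q}(u)=\begin{cases}-[u]&u\in\Z_p^\times,\\-1&u\in p\Z_p.\end{cases}
\]
For $q=1$ it is Morita's function $\Gamma_p$, which satisfies $\Gamma_p(u)\Gamma_p(-u)=1$ on $p\Z_p$.

We write $x=q^\sigma$ and $y_i=[\sigma_i]$. For $q\ne1$, polynomials in $y$ are the same as polynomials in $x$. The supremum norm of a function of $\sigma\in\Z_p^r$ is denoted by $\|\cdot\|$.

\begin{prop}\label{mahler}
\textup{(a) (Amice \cite{Am})} A locally analytic function $\varphi$ on $\Z_p^r$ is a sum $\sum_n\varphi_n$ of polynomials in $y$ with $\deg\varphi_n\le n$ and $\|\varphi_n\|=O(\rho^n)$ for some $\rho<1$. The sum converges together with all derivatives.

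\textup{(b)} Let $g$ be a polynomial in $y$ of degree at most $p^l$ in each variable. Then $|g(\sigma)|\le\|g\|$ whenever $\sigma$, taken in any valued extension of $\Q_p$, is within distance $p^{-l}$ of $\Z_p^r$.

\textup{(c)} The function $\Gamma_{p,q}$ is locally analytic.
\end{prop}

\begin{proof}
Amice's theorem says that a continuous function is locally analytic exactly when its Mahler coefficients decay exponentially. The Mahler series then converges analytically on small balls. This gives (a).

For (b), the Mahler coefficients of $g$ are bounded by $\|g\|$, so it is enough to treat $\binom yk$ with $k\le p^l$. Its numerator has valuation at least $\sum_{i=1}^l\lfloor k/p^i\rfloor$, which is the valuation of $k!$.

For (c), the first difference of $\log\Gamma_{p,q}$ is locally analytic. Taking differences shifts Mahler coefficients, so $\log\Gamma_{p,q}$ is locally analytic. By continuity so is $\Gamma_{p,q}$.
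\end{proof}

\section{Results for the tripled quiver}

Using \eqref{winiso}, we define an operator $\sS=1+O(z)$ on $\tK$ by
\[
\sS(f|_{\tY})=\sI^f,\qquad f\in\Win .
\]
In this section we show that $K$ is an $\sS$-invariant subspace of $\tK$ on which $\sS=\Psi^{-1}$.

\subsection{Classes supported on the zero fiber of the potential}

Let $j:Y_0\hookrightarrow\tY$ be the hypersurface $\cW=0$. We write $G_0$ for the Grothendieck group of $T$-equivariant coherent sheaves.

\begin{prop}\label{iota}
The rule $\tau|_X\mapsto\tau\Delta|_{\tY}$ defines an injective map $\iota:K_T(X)\to K_T(\tY)$ of $R(G\times T)$-modules. Its image is $j_*G_0(Y_0)$, and $\iota(\alpha)|_Y=i_*\alpha$.
\end{prop}

\begin{proof}
First, $j_*$ kills the class of every perfect complex $\mathcal E$ on $Y_0$. Indeed, $\cW$ is invariant, so $j^*j_*\mathcal E$ is an extension of $\mathcal E$ by $\mathcal E[1]$. Hence $j_*\mathcal E$ pairs to zero with every class having proper support in $Y_0$. This includes the dual classes described after \eqref{winiso}.

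At a critical point $(n,\xi)$ of $\cW$ the element $\xi$ fixes $n$, and therefore fixes $(n,\xi)$. If the point is stable, then $\xi=0$ and $n\in N^s$. So $Y_0$ is smooth outside the open set $Y_0^\circ$ on which $n$ is stable. Sheaves supported outside $Y_0^\circ$ are thus perfect.

The set $Y_0^\circ$ is the union of a closed part, which is a vector bundle over $X$, and an open part, which is a vector bundle over $Y\setminus X$. The groups $G_0$ of both parts are generated by tautological classes. The Koszul complex of $\mu$ on $\tY$ defines a class $\mathsf k\in G_0(Y_0)$ with $j_*\mathsf k=\Delta$, and $\mathsf k|_{Y_0^\circ}$ is the structure sheaf of the closed part. By the localization sequences, $G_0(Y_0)$ is generated by perfect classes and the classes $\tau\mathsf k$. Moreover $\tau\mathsf k$ is a perfect class if $\tau|_X=0$. So $\iota$ is well defined and has the stated image. It is injective because its composition with restriction to $Y$ is $i_*$.
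\end{proof}

From now on we regard $K$ as a subspace of $\tK$ via $\iota$. Let $\mathcal I\subset R(G\times T)$ be the ideal of classes of equivariant complexes on $M$ that are exact outside $\cW^{-1}(0)$. It contains $\Delta$ and does not depend on $\theta$.

\begin{prop}\label{invariant}
\textup{(a)} If $f\in\Win$ restricts to a class in the image of $\iota$, then $f\in\mathcal I$.

\textup{(b)} If $f\in\mathcal I$, then the coefficients of $\sI^f$ lie in $K(q)$.

\noindent In particular $\sS$ preserves $K$.
\end{prop}

\begin{proof}
(a) Let $\mathcal E$ be an equivariant coherent sheaf on $Y_0$. The complex
\[
\RHom(\mathcal T,j_*\mathcal E)\otimes^L_{\mathcal A}(\mathcal U\otimes\mathcal O_M)
\]
on $M$ is bounded and restricts to $j_*\mathcal E$. Its class is the character of its derived fiber at the origin, which lies in $\Win$. The construction is linear over $\C[M]^G$, so $\cW$ kills the cohomology of this complex. Thus the class lies in $\mathcal I$. The claim now follows from Proposition \ref{iota} and \eqref{winiso}.

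(b) Represent $f$ by a complex of equivariant vector bundles that is exact outside $\cW^{-1}(0)$, and fix $d$. The restriction of this complex to $M^0$ splits into weight spaces for $d$. If $f_k$ is the class of the $k$-th one, then $f(xq^d)=\sum_kq^kf_k$. Pull these complexes back along the $P_d$-equivariant projection $M^{\ge0}\to M^0$. The projection preserves $\cW$, because $\cW$ has weight zero. So each $f_k$ is supported on the locus $\cW=0$ in $F_d(M)$. The push-forward of $f(xq^d)u_d$ along \eqref{Fd} is therefore supported on $Y_0$.
\end{proof}

\subsection{Relations between descendents}

Let $D=\prod_{\alpha>0}(1-x^\alpha)$ and $\Sym(g)=\sum_{\omega\in W}\omega(g/D)$. By the Weyl character formula, $\Sym$ is push-forward from the flag bundle, so it induces a map $K_T(M^s/H)\to K_T(\tY)$. Put
\[
\sB_d(x)=\prod_{e\in E}\frac{(b_ex^{\nu_e})_{\pr{\nu_e,d}}}{(qc_ex^{\nu_e})_{\pr{\nu_e,d}}},\qquad
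\zeta^d=z^{\bar d}\prod_{\alpha>0}\hbar^{\pr{\alpha,d}} .
\]
Combining the factors of $\alpha$ and $-\alpha$ in \eqref{Idef}, we find $z^{\bar d}\sA_d=\zeta^d\,\sB_d\,D(xq^d)/D(x)$. Therefore, for any Laurent polynomial $g$,
\begin{equation}\label{abel}
\sI^{\Sym g}=\sum_{d\in\Lambda}\zeta^d\,\Sym\big(g(xq^d)\,\sB_d(x)\big).
\end{equation}
Each term on the right vanishes in $\tK(q)$ unless \eqref{cone} holds, since $\sB_d$ contains the factor $\eu(M^{<0})$.

For a cut $\lambda$ let
\[
R_\lambda(x)=\prod_{\pr{\nu_e,\lambda}=1}(1-c_ex^{\nu_e})\prod_{\pr{\nu_e,\lambda}=-1}(1-b_ex^{\nu_e}).
\]
Directly from the definition,
\begin{equation}\label{shift}
R_\lambda(xq^{d+\lambda})\,\sB_{d+\lambda}(x)=R_{-\lambda}(xq^d)\,\sB_d(x).
\end{equation}
Shifting $d$ by $\lambda$, we see that \eqref{abel} vanishes when $g$ is one of the polynomials
\begin{equation}\label{rel}
x^\chi\big(R_\lambda-q^{\pr{\chi,\lambda}}\zeta^\lambda R_{-\lambda}\big),\qquad\chi\in\Lambda^* .
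\end{equation}

In the next proposition $b_e$ and $c_e$ are independent variables. A Laurent polynomial has \emph{degree at most $n$} if all its exponents lie in $[-n,n]$. For a large constant $C_0$ put
\[
\Pi_n=\prod_{\text{cuts }\lambda}\ \prod_{j=0}^{C_0n}\Big(1-q^j\zeta^\lambda\prod_{\pr{\nu_e,\lambda}=1}b_e/c_e\Big).
\]
Under the specialization \eqref{bc}, the factors of $\Pi_n$ become $1-q^j\hbar^{e(\bar\lambda)}z^{\bar\lambda}$.

\begin{prop}\label{reduce}
There is a linear map
\[
g\longmapsto\red(g)=\sum_{\chi\in Z-\varepsilon\theta}r_\chi(g)\,x^\chi
\]
such that $g-\red(g)$ is a linear combination of the relations \eqref{rel}. If $g$ has degree at most $n$, where $n\ge1$, then $\Pi_n\,r_\chi(g)$ is a Laurent polynomial in $z,q,\hbar,b,c$, of degree at most $Cn$ in $z$.
\end{prop}

\begin{proof}
It suffices to treat a monomial of degree at most $n$. Choose a generic $\delta\in\Lambda^*\otimes\mathbb R$ such that $\delta+Z$ contains its exponent, and move $\delta$ along a straight segment to $-\varepsilon\theta$. The set of lattice points in $\delta+Z$ changes only when $\delta$ crosses a wall $\pr{\delta,\lambda}=j$ with $\lambda$ a cut and $j\in\Z$. The walls are crossed one at a time, and each at most once. Choose the sign of $\lambda$ so that $\pr{\delta,\lambda}$ decreases. Then $0\le j\le C_0n$.

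Let $\delta$ lie on such a wall, and let $\nu^+$ be the sum of the $\nu_e$ with $\pr{\nu_e,\lambda}=1$. The lattice points about to leave $\delta+Z$ lie on the face where $\lambda$ is maximal. They have the form $\chi+\nu^+$ with
\[
\chi\in\delta+\sum_{\pr{\nu_e,\lambda}=0}[0,1]\,\nu_e,\qquad\text{so that}\quad\pr{\chi,\lambda}=j .
\]
For this $\chi$, all exponents in \eqref{rel} lie in $\delta+Z$, and only $\chi+\nu^+$ lies on that face. The other exponents lie in the zonotope after the wall has been crossed. The coefficient of $x^{\chi+\nu^+}$ is, up to sign and a monomial in the $c_e$, the factor of $\Pi_n$ labeled by $(\lambda,j)$. So we can eliminate all departing monomials at the cost of this single denominator, with numerators linear in $\zeta^\lambda$. There are at most $Cn$ walls.
\end{proof}

\subsection{A formula for the capped vertex}

We return to the specialization \eqref{bc} and set
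\[
\Red(f)=\frac1{|W|}\Sym\big(\red(Df)\big),\qquad f\in R(G\times T).
\]
The polynomial $D\cdot\Sym(x^\chi)$ has exponents in $Z-\varepsilon\theta$ whenever $\chi$ lies there. The Newton polytope of $D$ is $\sum_{\alpha>0}[0,1]\alpha$, so $\Sym(x^\chi)\in\Win$. Thus $\Red(f)$ is an element of $\Win$ with coefficients rational in $z$. We identify it with its restriction to $\tY$. By \eqref{abel} and Proposition \ref{reduce},
\begin{equation}\label{factor}
\sI^f=\sS\cdot\Red(f).
\end{equation}
In particular $\Red$ does not depend on the choices made.

\begin{prop}\label{limits}
If the exponents of $f$ lie in $Z_0$, the coefficients of $\sI^f$ are regular at $q=0$ and at $q=\infty$. The coefficients of $\sS-1$ vanish at $q=\infty$.
\end{prop}

\begin{proof}
The ratio $(\hbar w)_m/(qw)_m$ is $O(q^{-\max(m,0)})$ as $q\to\infty$ and $O(q^{-\min(m,0)})$ as $q\to0$. The factors of the roots in $\sA_d$ are bounded in both limits. For $\chi\in Z_0$ we have
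\[
\sum_{w\in\Rep}\min(\pr{w,d},0)\le\pr{\chi,d}\le\sum_{w\in\Rep}\max(\pr{w,d},0).
\]
This proves the first claim. If $\chi\in Z_0-\varepsilon\theta$ and $d\neq0$ satisfies \eqref{cone}, the second inequality is strict. This proves the second.
\end{proof}

\begin{thm}\label{capped}
\textup{(a)} On $K\subset\tK$ we have $\Psi^{-1}=\sS$, and for every descendent $\tau$
\[
\hV^\tau=\Red(\tau\Delta).
\]
\textup{(b)} If $\tau$ has degree at most $n$, then $\Pi_{n+C}\hV^\tau$ is a Laurent polynomial in $z$ of degree at most $C(n+1)$.

\noindent\textup{(c)} If $\theta'$ is another stability condition, there is an invertible operator $\mathsf C(z):K_\theta\to K_{\theta'}$, rational in $z$ and independent of $q$, such that $\hV^\tau_{\theta'}=\mathsf C(z)\hV^\tau_\theta$ for all $\tau$. It is a gauge equivalence between the two quantum difference equations.
\end{thm}

\begin{proof}
(a) By Proposition \ref{invariant}, the series $\sI^{\tau\Delta}$ has coefficients in $K(q)$. By Propositions \ref{bare} and \ref{iota} it equals $\V^\tau$. Since $\sS$ preserves $K$, equation \eqref{factor} shows that $\Red(\tau\Delta)$ lies in $K$ and that
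\begin{equation}\label{birk}
\hV^\tau=\Psi\,\sS\cdot\Red(\tau\Delta).
\end{equation}
Both $\hV^\tau$ and $\Red(\tau\Delta)$ begin with $\tau|_X$, and the coefficients of both are Laurent polynomials in $q$. Let $\tau$ run over lifts of a basis of $K$. Then \eqref{birk} shows that the coefficients of $\Psi\sS$ are Laurent polynomials in $q$. By Theorem \ref{okthm} and Proposition \ref{limits}, the coefficients of $\Psi\sS-1$ are regular at $q=0$ and vanish at $q=\infty$. Hence $\Psi\sS=1$.

(b) This follows from (a) and Proposition \ref{reduce}.

(c) The relations \eqref{rel} do not depend on $\theta$, so $\Red_{\theta'}\circ\Red_\theta=\Red_{\theta'}$. By Proposition \ref{invariant}(a), the space $K_\theta$ is spanned by $\Win_\theta\cap\mathcal I$. By Proposition \ref{invariant}(b) and \eqref{factor}, $\Red_{\theta'}$ maps this space to $K_{\theta'}$. Let $\mathsf C(z)$ be this map. Its inverse is obtained by exchanging $\theta$ and $\theta'$, and (a) gives $\hV^\tau_{\theta'}=\mathsf C\hV^\tau_\theta$.

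For $f\in\Win_\theta$, the coefficients of $\mathsf Cf=\sS_{\theta'}^{-1}\sI^f_{\theta'}$ are Laurent polynomials in $q$. They are regular at $0$ and $\infty$ by Proposition \ref{limits}, hence constant.

Finally, $L_\chi\V^\tau(zq^\chi)=\V^{L_\chi\tau}(z)$, so \eqref{qde} gives $\sM_\chi(z)\hV^\tau(zq^\chi)=\hV^{L_\chi\tau}(z)$. It follows that $\sM_{\chi,\theta'}(z)\,\mathsf C(zq^\chi)=\mathsf C(z)\,\sM_{\chi,\theta}(z)$.
\end{proof}

For example, let $X=T^*\mathbb P^1$, with $\Rep=x/a_1+x/a_2$ and $\theta>0$. The window is spanned by $1$ and $x$, and the relation \eqref{rel} with $\chi=0$ is
\[
(1-x/a_1)(1-x/a_2)-z(1-\hbar x/a_1)(1-\hbar x/a_2).
\]
Solving for $x^2$ gives $\hV^{x^2}$, with a pole at $\hbar^2z=1$.

\section{Derivation of the Frobenius intertwiner}

In this section $q\in1+p\Z_p$ and $q\ne1$.

\subsection{A $p$-adic bound for the reduction}

\begin{prop}\label{estimate}
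Specialize $\hbar,b_e,c_e$ to any elements of $q^{\Z_p}$. Let $g\in\Q_p[x^{\pm1}]$ have degree at most $n$, where $n\ge1$. Then all coefficients of the Laurent polynomial $\Pi_n\,r_\chi(g)$ in $z$ have absolute value at most $Cn^C\|g\|$.
\end{prop}

\begin{proof}
We may assume $\|g\|=1$. Let $l\ge1$ be minimal with $p^l\ge2n$.

\emph{Generic parameters.} Add to the exponents $\log_qb_e$ and $\log_qc_e$ elements of absolute value $p^{-l}$ in a complete extension of $\Q_p$. Choose them so that their quotients by $p^l$ have algebraically independent residues. The coefficients to be estimated are Laurent polynomials in $b$ and $c$. Their absolute values at the new point equal their Gauss norms on the polydisk of radius $p^{-l}$ around the old exponents. So it suffices to prove the bound at the new point.

\emph{Scalar solutions.} The torus fixed points of $M'/\!\!/_\theta H$ correspond to the subsets $\bb\subset E$ that give bases of $\Lambda^*$. Write $\theta=\sum_{e\in\bb}\theta_e\nu_e$; all $\theta_e$ are nonzero. The Chern roots $x_\bb$ at the fixed point are determined by the following equations for $e\in\bb$:
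\[
c_ex_\bb^{\nu_e}=1\ \text{ if }\theta_e>0,\qquad b_ex_\bb^{\nu_e}=1\ \text{ if }\theta_e<0 .
\]
Put
\[
\sJ_\bb^g=\sum_{d\in\Lambda}\zeta^d\,g(x_\bb q^d)\,\sB_d(x_\bb).
\]
A term vanishes unless $\theta_e\pr{\nu_e,d}\ge0$ for all $e\in\bb$, which implies \eqref{cone}. By \eqref{shift}, these series vanish on the relations \eqref{rel}. Therefore
\begin{equation}\label{system}
\sJ_\bb^g=\sum_{\chi\in Z-\varepsilon\theta}r_\chi(g)\,\sJ_\bb^{x^\chi}.
\end{equation}
By Theorem \ref{hls} and the localization theorem, the matrix $(x_\bb^\chi)$ is square and its determinant is a nonzero Laurent polynomial in $b,c$, independent of $n$. A term of top degree in this polynomial shows that at our generic point
\begin{equation}\label{detbound}
|\det(x_\bb^\chi)|\ge p^{-Cl}.
\end{equation}

\emph{Size of the coefficients.} Consider a nonzero $\sB_d(x_\bb)$. The powers of $1-q$ cancel, and $|[u]|=|u|$. So, in absolute value, the factor of each $e$ is a ratio of two products of $m=|\pr{\nu_e,d}|$ consecutive numbers $u+k$.

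Each such product is either $\pm m!$, or $u$ involves one of the generic elements with coefficient $\pm1$. In the second case $|u+k|=\max(|u_0+k|,p^{-l})$ for some $u_0\in\Z_p$. The valuation of the product is then $\sum_{i=1}^l\#\{k:p^i\mid u_0+k\}$, which differs from $m/(p-1)$ by at most $l+mp^{-l}$. The valuation of $m!$ differs from $m/(p-1)$ by at most $1+\log_pm\le1+l+mp^{-l}$. The main terms cancel in the ratio, so
\[
|\sB_d(x_\bb)|\le p^{\,C(l+|d|p^{-l})}.
\]
Also $|g(x_\bb q^d)|\le1$, by Proposition \ref{mahler}(b) applied to $(x_1\cdots x_r)^ng$.

\emph{Cramer's rule.} For $0<\varrho\le1$ consider the Gauss norm
\[
\Big|\sum_\beta h_\beta z^\beta\Big|_\varrho=\sup_\beta|h_\beta|\,\varrho^{\,\theta\cdot\beta}.
\]
It is multiplicative on series whose terms tend to zero. Take $\varrho=p^{-C_1p^{-l}}$ with $C_1$ a large constant. By \eqref{cone} and the bounds just proved, all series $\sJ_\bb$ in \eqref{system} converge and have norm at most $p^{Cl}$. The norm of $\det(\sJ_\bb^{x^\chi})$ is at least that of its constant term, which is bounded below by \eqref{detbound}. Cramer's rule gives
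\[
|\Pi_n\,r_\chi(g)|_\varrho\le p^{Cl}\,|\Pi_n|_\varrho\le p^{Cl}\varrho^{-Cn}.
\]
Since $\Pi_n\,r_\chi(g)$ has degree at most $Cn$, its coefficients are bounded by $p^{Cl}\varrho^{-Cn}$, with a larger $C$. Finally $p^l\le2pn$, and $\varrho^{-n}$ is bounded because $np^{-l}\le1$.
\end{proof}

\subsection{The Frobenius pullback as a descendent}\label{frobsec}

Under \eqref{bc}, the value of a weight of $M$ or of $\g$ at a point $x_\bb$ is a character of $T$. We list all nontrivial characters obtained in this way, together with the normal weights of $X^T\subset X$ and $Y^T\subset Y$. This is the finite set that defines non-resonance.

Fix a non-resonant $s$. Let $K_a$ and $\tK_a$ be the specializations of $K_T(X)$ and $K_T(\tY)$ at $a=q^s$. By the localization theorem, $i_*$ at $a$ is, up to invertible factors, the push-forward $K(X^T)\to K(Y^T)$, just as it is over $\F$. So it remains injective, and $K_a\subset\tK_a$.

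The algebra $\tK_a$ is a finite-dimensional quotient of $\Q_p[x^{\pm1}]^W$, supported on the $W$-orbits of the points $x_\bb$. To see this, let $x$ be a point in the support of the specialized ring $K_T(M^s/H)$. Let $M''\subset M$ be the sum of the weight spaces with $w(x)=1$. The Koszul class of $M''$ is invertible at $x$, so $M''$ meets $M^s$. Its weights thus contain a basis whose cone contains $\theta$, and $x=x_\bb$ for that basis.

It follows that the factors $1-q^kw$ with $k\neq0$ are invertible. So $\sS$, $\Psi$ and the identity \eqref{factor} specialize to $a$, both for $q$ and for $q^p$. Moreover $x_\bb=q^\sigma$ with $\sigma\in p\Z_p^r$. A $W$-invariant function of $\sigma$ that is analytic near these points defines, through its Taylor series, an element of $\tK_a$. In this way \eqref{gamma} defines an element $\Gamma_X\in\tK_a$ that preserves $K_a$. We also view $\Gamma_X$ as a $W$-invariant locally analytic function of $\sigma\in\Z_p^r$.

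In the same way \eqref{Idef} defines $\sI^f$ for any $W$-invariant locally analytic function $f(\sigma)$, with $f(\sigma+d)$ in place of $f(xq^d)$. The simple poles of $\sA_d$ along $D=0$ cancel in the sum over a $W$-orbit, as they do for polynomials. Each coefficient of $\sI^f$ depends linearly on finitely many derivatives of $f$ at finitely many points. Define
\[
\varphi(\sigma)=\begin{cases}\Gamma_X(\sigma)&\sigma\in p\Z_p^r,\\0&\text{otherwise.}\end{cases}
\]

\begin{prop}\label{pullback}
For $f\in R(G\times T)$ we have $\Gamma_X\cdot\sI^f(z^p;q^p)=\sI^{f\varphi}(z;q)$.
\end{prop}

\begin{proof}
Let $u$ be near $p\Z_p$ and let $m\in\Z$. By the functional equation of $\Gamma_{p,q}$,
\begin{equation}\label{poch}
\frac{(q^u;q)_{pm}}{(q^u;q^p)_m}=\frac{(q^{u+1};q)_{pm}}{(q^{u+p};q^p)_m}=(-1)^{pm}(1-q)^{(p-1)m}\,\frac{\Gamma_{p,q}(u+pm)}{\Gamma_{p,q}(u)} .
\end{equation}
Apply this to every Pochhammer symbol in $\sA_{pd}$. The elementary factors cancel between numerators and denominators, and we get
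\[
\Gamma_X(\sigma)\,\sA_d(x;q^p)=\Gamma_X(\sigma+pd)\,\sA_{pd}(x;q)
\]
for $\sigma$ near $p\Z_p^r$. Multiply by $z^{p\bar d}f(xq^{pd})$ and sum over $d$. The result is $\sI^{f\varphi}$, because $\varphi(\sigma+d)=0$ for $d\notin p\Lambda$.
\end{proof}

\begin{thm}\label{main}
For non-resonant $s$, the operator $U(z)=\Psi(z;q)\,\Gamma_X\,\Psi(z^p;q^p)^{-1}$ on $K_a$ is overconvergent, and
\[
\sM_\chi(z;q)\,U(zq^\chi)=U(z)\,\sM_\chi(z^p;q^p).
\]
\end{thm}

\begin{proof}
The identity follows from \eqref{qde}, since $\Gamma_X$ commutes with $L_\chi$. By Theorem \ref{capped}(a), $U$ is the restriction to $K_a$ of the operator
\[
\widetilde U=\sS(z;q)^{-1}\,\Gamma_X\,\sS(z^p;q^p)
\]
on $\tK_a$. It is enough to prove that $\widetilde U$ is overconvergent.

Write $\varphi=\sum_n\varphi_n$ as in Proposition \ref{mahler}(a). After averaging, the $\varphi_n$ are $W$-invariant. Let $f$ be one of the irreducible characters that form a basis of $\Win$. Proposition \ref{pullback} and \eqref{factor} give
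\begin{equation}\label{Useries}
\widetilde Uf=\sS^{-1}\sI^{f\varphi}=\sum_{n\ge0}\sS^{-1}\sI^{f\varphi_n}=\sum_{n\ge0}\Red(f\varphi_n),
\end{equation}
where the sums converge coefficientwise. By Propositions \ref{reduce} and \ref{estimate},
\[
\Red(f\varphi_n)=\mathsf N_n(z)/\Pi_{n+C}(z),
\]
where $\mathsf N_n$ is a Laurent polynomial of degree at most $C(n+1)$ whose coefficients are $O(n^C\rho^n)$.

The numbers $q^j\hbar^{e(\beta)}$ are congruent to $1$ modulo $p$. So for $\eta$ close to $1$, each factor of $\Pi_n$ has absolute value at least $\eta^C$ on $\mathcal D_\eta$. The $n$-th term of \eqref{Useries} is therefore $O(n^C\rho^n\eta^{-Cn})$ on $\mathcal D_\eta$. For $\eta$ close enough to $1$, the sum converges uniformly to an analytic function.

In the part of $\mathcal D_\eta$ described after Definition \ref{overdef}, the factors of $\Pi_n^{-1}$ expand into convergent geometric series. The same bound holds for every term of the resulting expansions, so the double series may be rearranged. Hence $\widetilde Uf$ is the expansion of this analytic function.
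\end{proof}

\begin{cor}\label{congr}
The coefficients of $U(z)$ are bounded. There is a constant $C_s$ such that, for every $k\ge1$, the matrix $U(z)$ is congruent modulo $p^k$ to a rational function with denominator $\prod_{0<\beta\le\vv}(1-z^\beta)^{C_sk}$.
\end{cor}

\begin{proof}
The expansion of $\Pi_n^{-1}$ has integral coefficients. So only the terms of \eqref{Useries} with $n=O(k)$ survive modulo $p^k$. In each of them, expand the factors of $\Pi_{n+C}^{-1}$ in powers of $(1-q^j\hbar^{e(\beta)})z^\beta/(1-z^\beta)$.
\end{proof}

For $X=\Hilb^n(\C^2)$, the poles modulo $p^k$ lie at $z=0$ and at roots of unity of order at most $n$.

\section{Results for quantum connections}

\subsection{Nakajima Varieties}

In cohomology we write $\sigma,s,\kappa$ for the additive versions of $x,a,q$. Each factor $1-q^kw$ in $\sA_d$, $\sB_d$, $R_\lambda$, $D$ and $\Delta$ is replaced by the linear form $k\kappa+w$, and $\zeta^d$ becomes $z^{\bar d}$. As before, the sign $(-1)^{\deg T^{1/2}}$ is absorbed into $z$.

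Localization gives Proposition \ref{bare} and the equation $\hV^\tau=\Psi\V^\tau$. Now the coefficients of $\hV^\tau$ are polynomials in $\kappa$, and those of $\Psi-1$ vanish at $\kappa=\infty$. The operator $\Psi(z;\kappa)z^{-\sigma/\kappa}$ is the fundamental solution of the quantum differential equation of quasimap theory. That theory is related to Gromov--Witten theory by the wall-crossing formula of \cite{CK,Zho}.

The window must be replaced by a space of polynomials. Call $A\subset E$ \emph{small} if the $\nu_e$ with $e\notin A$ span $\Lambda^*$. Let $\mathcal P$ be the span of the products $g_A=\prod_{e\in A}\nu_e(\sigma)$ over small $A$. This is the central space of zonotopal algebra \cite{HR}.

\begin{prop}\label{cohwin}
With $\mathcal P$ in place of the monomials in $Z-\varepsilon\theta$, and $\Sym\mathcal P$ in place of $\Win$, Proposition \ref{reduce} and Theorem \ref{capped}\textup{(a),(b)} hold in cohomology. The denominator for a descendent of degree $n$ is $\prod_\lambda(1-z^{\bar\lambda})^{O(n)}$.
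\end{prop}

\begin{proof}
\emph{Reduction.} For a cut $\lambda$ let $g_\lambda$ be the product of the $\nu_e$ with $\pr{\nu_e,\lambda}\ne0$. If $A$ is small, any linear form times $g_A$ is a combination of the $g_{A\cup\{e\}}$ with $e\notin A$. Each of these lies in $\mathcal P$ or is divisible by some $g_\lambda$. By induction, every homogeneous polynomial is the sum of an element of $\mathcal P$ and of multiples $g\,g_\lambda$.

The relations \eqref{rel} become $g(\sigma)R_\lambda-z^{\bar\lambda}g(\sigma+\kappa\lambda)R_{-\lambda}$. Their part of top degree in $\sigma$ is $(1-z^{\bar\lambda})g\,g_\lambda$. So we can lower the degree in $\sigma$ one step at a time, each time dividing by $\prod_\lambda(1-z^{\bar\lambda})$. The numerators are polynomial in the parameters. This proves Proposition \ref{reduce}.

\emph{Bases.} For $\pr{\theta,\lambda}>0$, the class $R_\lambda$ vanishes in the equivariant cohomology of $M'/\!\!/_\theta H$. So the same induction shows that $\mathcal P$ generates this cohomology, and that $\Sym\mathcal P$ generates $H_T^*(\tY)$.

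Let $A$ be small, and choose a basis $\bb\subset E\setminus A$. Let $\chi$ be the lattice point in $\sum_{e\in\bb}[0,1]\nu_e-\varepsilon\theta$. The polynomial
\begin{equation}\label{lift}
x^\chi\prod_{e\in A}(x^{\nu_e}-1)/t
\end{equation}
has exponents in $Z-\varepsilon\theta$, and for $x=e^{t\sigma}$ it tends to $g_A$ as $t\to0$. Thus $\mathcal P$ lies in the limit of the window for $H$. After rescaling by a power of $t$, the space $\Sym\mathcal P$ lies in the limit of $\Win$. Equivariant $K$-theory and cohomology have the same rank for these quotients. Hence $\mathcal P$ and $\Sym\mathcal P$ are freely generating subspaces, and $\sS$ is defined.

\emph{Invariance of $H_T^*(X)$.} Fix generic complex $s$ and $\kappa$, and put $a=e^{ts}$ and $q=e^{t\kappa}$. For small $t\neq0$, the substitution $x=e^{t\sigma}$ identifies the specialized $K$-theories of $X$, $Y$ and $\tY$ with the specialized cohomology rings. The two versions of $\Delta$ differ by a unit. So Proposition \ref{iota} identifies the localized cohomology of $X$ with the ideal generated by $\Delta$, and this ideal does not depend on $t$.

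As $t\to0$, each coefficient of the $K$-theoretic series $\sI^f$ tends to its cohomological version, provided that $f$ tends to a polynomial in $\sigma$. By \eqref{lift}, the same is true for $\sS$. By Proposition \ref{invariant}, the cohomological $\sS$ therefore preserves the ideal, and the coefficients of $\sI^{\tau\Delta}$ lie in it.

\emph{Rigidity.} As $\kappa\to\infty$, each $e$ with $\pr{\nu_e,d}\ne0$ contributes $O(\kappa^{-1})$ to $\sB_d$. If $A$ is small and $d\ne0$, at least one such $e$ lies outside $A$. So $g_A(\sigma+\kappa d)\sB_d\to0$, and the coefficients of $\sS-1$ vanish at $\kappa=\infty$. By \eqref{birk}, the coefficients of $\Psi\sS$ are polynomials in $\kappa$. Hence $\Psi\sS=1$.
\end{proof}

\begin{thm}\label{cohmain}
For non-resonant $s\in p\cdot\mathrm{cochar}(T)\otimes\Z_p$, the operator
\[
\Psi(z;1)\,\Gamma_p(TX)\,\Psi(z^p;p)^{-1}
\]
on the specialization of $H^*_T(X)$ at $s$ is overconvergent.
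\end{thm}

\begin{proof}
By Proposition \ref{cohwin}, the proof of Proposition \ref{estimate} applies with $q=1$ and $\kappa=1$. The matrix $(x_\bb^\chi)$ is replaced by the matrix of values of a basis of $\mathcal P$ at the fixed points. Its determinant is a nonzero polynomial in the parameters, so \eqref{detbound} holds. The remaining estimates were made for the additive exponents and are unchanged.

The identity \eqref{poch} holds for additive Pochhammer symbols with steps $1$ and $p$, without the power of $1-q$. So Proposition \ref{pullback} and the proof of Theorem \ref{main} apply as well. Finally, $\Gamma_p(u)^{-1}=\Gamma_p(-u)$ on $p\Z_p$, which shows that \eqref{gamma} equals $\Gamma_p(TX)$ when $q=1$.
\end{proof}

\subsection{Fano Quotients}

Now let $G$ be any connected reductive group, with cocharacter lattice $\Lambda$. Let $V$ be a representation with $\C[V]^G=\C$, and put $\theta=\det V$. Assume that the $\theta$-semistable locus is nonempty and that $G$ acts freely on it. Then $X=V/\!\!/_\theta G$ is a Fano manifold with $c_1=c_1(L_\theta)$, and $H^*(X,\Q)$ is generated by tautological classes.

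Choose $\pi$ with $\pi^{p-1}=-p$. Let $\star$ be the small Gromov--Witten quantum product, with curves of class $\beta$ weighted by $(\pi t)^{c_1\cdot\beta}$. Let $\Psi(t)=1+O(t)$ be the series such that $\Psi(t)t^{-c_1}$ is flat for the connection $t\partial_t+c_1\star$. Let $p^{-\deg}$ act on $H^{2k}(X)$ by $p^{-k}$. The conjecture of \cite{BPS} for $X$ is the following statement.

\begin{thm}\label{fano}
The series $U(t)=\Psi(t)\,\Gamma_p(TX)\,p^{-\deg}\,\Psi(t^p)^{-1}$ has $p$-adic radius of convergence greater than $1$.
\end{thm}

\begin{proof}
Write $\{u\}_m=\Gamma(u+m+1)/\Gamma(u+1)$, which is a rational function of $u$. The computation of Proposition \ref{bare} gives the bare vertex at $\kappa=1$ (see also \cite{We}):
\begin{equation}\label{fanobare}
\V^\tau(t)=\sum_{d\in\Lambda}t^{\pr{\theta,d}}\,\tau(\sigma+d)\prod_{w\in V}\frac{\pi^{\pr{w,d}}}{\{w\}_{\pr{w,d}}}\prod_{\alpha>0}(-1)^{\pr{\alpha,d}}\frac{\alpha+\pr{\alpha,d}}{\alpha}.
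\end{equation}
Here $w$ and $\alpha$ are linear forms in the Chern roots $\sigma$, and only $d$ satisfying \eqref{cone} contribute. The capping equation and the wall-crossing formula of \cite{CK,Zho} give
\begin{equation}\label{fanocap}
\Psi(t)\,\V^\tau(t)=e^{c\pi t}\,\hV^\tau(t),
\end{equation}
where $c$ is the $H^0$-component of the coefficient of $\pi t$ in $\V^1$.

For dimension reasons, the coefficient of $t^k$ in $\hV^\tau$ lies in $H^{\le2(\deg\tau-k)}(X)$. So $\hV^\tau$ is a polynomial in $t$ of degree at most $\deg\tau$. Let $\tau_1,\tau_2,\dots$ be homogeneous lifts of a basis of $H^*(X,\Q)$. The matrix $\widehat{\mathbf V}$ with columns $\hV^{\tau_i}$ is then unitriangular and has a polynomial inverse. Let $\mathbf V$ be the matrix with columns $\V^{\tau_i}$.

\emph{The number $c$ is an integer.} Only fixed components $F_d(V)$ with $\pr{\theta,d}=1$ that dominate $X$ can contribute to $c$. Take a general quasimap in such a component, and let $\mathcal Q$ be the cokernel of $\g\to V$ on $\mathbb P^1$. The sections of $\mathcal Q$ generate its fiber at $\infty$, so $H^1(\mathcal Q)=0$ and $h^0(\mathcal Q)=\dim X+1$. The fixed part of $H^0(\mathcal Q)$ has dimension at least $\dim X$. The moving part contains the translation of the base point, which has weight $\kappa$. So the moving part is exactly this line, and the component contributes the degree of $F_d(V)\to X$.

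\emph{The estimate.} Let $g$ be a $W$-invariant polynomial of degree at most $n$, with $n\ge1$ and $\|g\|\le1$ on $\Lambda\otimes\Z_p$. Fix $d$, and let $p^l$ be the least power of $p$ exceeding $n$ and all integers $\pm\pr{w,d}$. Consider Gauss norms on the polydisk $|\sigma|\le p^{-l}$. The factor $g(\sigma+d)$ has norm at most $1$ by Proposition \ref{mahler}(b). The factor $\pi^m/\{w\}_m$ has norm at most $C(1+|m|)$, by the formula for the valuation of a factorial. The product over the roots has norm at most $Cp^{Cl}$.

The sum over the $W$-orbit of $d$ is analytic on the polydisk, and only its Taylor coefficients of degree at most $\dim X$ matter. By Cauchy's inequalities, the coefficient of $t^k$ in $\V^g$ is therefore at most $C(n+k)^C$.

It follows that $\V^g$ and $\mathbf V$ have Gauss norm at most $Cn^C$ at radius $p^{-1/n}$. The norm of $\det\mathbf V$ is at least that of its constant term. By \eqref{fanocap}, $\mathbf V^{-1}\V^g=\widehat{\mathbf V}^{-1}\hV^g$, and this is a polynomial of degree at most $n+C$. Cramer's rule shows that its coefficients, and hence those of $\hV^g$, are at most $Cn^C$.

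\emph{The pullback.} The functional equation of $\Gamma_p$ and the relation $\pi^{p-1}=-p$ give
\[
\Gamma_p(w)\,\frac{\pi^m}{\{w/p\}_m}=\Gamma_p(w+pm)\,\frac{\pi^{pm}}{\{w\}_{pm}} .
\]
The product over the roots in \eqref{fanobare} is unchanged when $(\sigma/p,d)$ is replaced by $(\sigma,pd)$. Also $\Gamma_p(TX)=\prod_w\Gamma_p(w)$, because the roots cancel in pairs. Therefore
\[
\Gamma_p(TX)\,p^{-\deg}\,\V^{\tau_i}(t^p)=\V^{\varphi}(t),
\]
where $\varphi(\sigma)=\tau_i(\sigma/p)\prod_w\Gamma_p(w)$ on $p\Lambda\otimes\Z_p$, and $\varphi=0$ elsewhere. Write $\varphi=\sum_n\varphi_n$ as in Proposition \ref{mahler}(a), with $W$-invariant $\varphi_n$. Then \eqref{fanocap} gives
\[
U(t)\,\hV^{\tau_i}(t^p)=e^{c\pi(t-t^p)}\sum_{n\ge0}\hV^{\varphi_n}(t).
\]
The $n$-th term is a polynomial of degree at most $n$ with coefficients $O(n^C\rho^n)$, so the sum converges for $|t|<\rho^{-1}$. Dwork's exponential $e^{\pi(t-t^p)}$ and its inverse have radius of convergence greater than $1$ \cite{Dw}, and $c$ is an integer. Since $\widehat{\mathbf V}(t^p)^{-1}$ is a polynomial, the theorem follows.
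\end{proof}

\end{document}
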